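\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\calO}{\mathcal O}
\newcommand{\calV}{\mathcal V}
\newcommand{\Vbar}{\overline V}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Cuspidal groups of Teichm\"uller curves]{Cuspidal groups of Teichm\"uller curves in genus two at arbitrary discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G30, 14H40, 32G15, 11F46}

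\begin{abstract}
We prove that a component of the Weierstrass Teichm\"uller curve
$W_D$ has finite cuspidal group if and only if it has genus zero.
This decides the Manin--Drinfeld property for every discriminant
$D$, square or not, and for every primitive Teichm\"uller curve
generated by a holomorphic one-form in genus two.

If $D$ is a square in $\Q_p$ for an odd prime $p$, the cuspidal
group has rank at least $\sqrt D/(8p)-16$. The rank therefore
exceeds $D^{1/4-\varepsilon}$ for all large $D$, and it is
$D^{1/2+o(1)}$ for almost all $D$.

The proof expands a derivative of an odd theta function in two
integral parameters. The expansion exhibits pairs of cusps which
meet modulo a prime at a smooth point of a normal model. The
component through that point dominates a modular curve $X_0(m)$,
and differentials on these components separate the $p$-adic
logarithms of the cuspidal divisors.
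\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The cusps of a hyperbolic Riemann surface of finite area are points
of a projective curve, and their differences generate a subgroup of
its Jacobian. For a congruence modular curve this cuspidal group is
finite, by the theorem of Manin and Drinfeld. Teichm\"uller curves
resemble modular curves: they have cusps, they are defined over
number fields, and they carry abelian varieties with real
multiplication. However, the proof of finiteness by Hecke operators
does not apply to them. We decide whether the cuspidal group is
finite for every Teichm\"uller curve generated by a genus-two form
with a double zero.

Two constructions are needed. To show that the group is infinite,
we produce one divisor of infinite order without knowing an equation
for the curve. To estimate its rank, we compare many such divisors
at a single prime. Both constructions come from one power series.

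\subsection*{The classification}
Let $D\geq5$ be an integer with $D\equiv0,1\pmod4$, and let $\calO_D$
be the quadratic ring of discriminant $D$. The Weierstrass curve
$W_D$ parametrizes pairs $(C,[\omega])$, where $C$ has genus two,
$\omega$ is a holomorphic one-form with a double zero, and $\Jac(C)$
has real multiplication by $\calO_D$ with eigenform $\omega$. It has
one or two components, each of which is a Teichm\"uller curve.
Square discriminants correspond to square-tiled surfaces.

For a component $V$, write $\Vbar$ for its smooth projective model.
The \emph{cuspidal group} $\mathcal C(V)\subset\Jac(\Vbar)$ is
generated by the differences of points of $\Vbar\setminus V$.
Denote its rank by $r(V)$. Put $K=\Q(\sqrt D)\subset\R$, so that
$K=\Q$ when $D$ is a square. Rationality refers to the model over
$K$ described in Proposition~\ref{prop:cusps}.

\begin{theorem}[The Manin--Drinfeld property in genus two]
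\label{thm:classification}
For every $D$ and every component $V$ of $W_D$, the group
$\mathcal C(V)$ is finite if and only if $\Vbar$ has genus zero.
If the genus is positive, there are two $K$-rational cusps whose
difference has infinite order.
\end{theorem}

The proof is in Section~\ref{subsec:classification}. By Mukamel's
list of the components of genus zero \cite[Corollary~1.4]{Muk14},
the finite cases are exactly the components with $D\leq41$ or
$D=49$, and the component $W_{81}^1$. The only primitive
Teichm\"uller curve generated by a genus-two form with simple zeros
is that of the regular decagon \cite{Mc06}, which has genus zero.
The equivalence in the theorem thus holds for all primitive
Teichm\"uller curves generated by one-forms in genus two.

\subsection*{Relation to earlier work on cuspidal groups}
The finiteness theorem for congruence groups is due to Manin and
Drinfeld \cite{Manin,Drinfeld}. It also holds for some noncongruence
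groups of unbounded genus, such as those of the Fermat curves
\cite{Rohrlich}. Scholl characterized torsion cuspidal divisors, for
any subgroup of finite index in $\SL_2(\Z)$, by the algebraicity of
an Eisenstein series \cite{Scholl}.

The curves $W_D$ were discovered by Calta and McMullen
\cite{Calta,Mc03}. Mukamel asked whether the cusps of Teichm\"uller
curves generate finite groups \cite[Section~1]{Muk14}. Kumar and
Mukamel computed equations for $W_D$ for the fundamental
discriminants below $100$. They found that
$\mathcal C(W_{44})\simeq\Z^2$, and also that six of their curves of
positive genus carry nonconstant units
\cite[Theorems~1.8 and~1.9]{KM}. Thus finiteness was known to fail
in an example. Their arguments use the explicit equations, and we
know of no earlier result that covers infinitely many discriminants.

\subsection*{The rank and its consequences}
The second theorem measures the failure of finiteness.

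\begin{theorem}[Independent cuspidal divisors]\label{thm:rank}
Let $p$ be an odd prime such that $D$ is a square in $\Q_p$. For
every component $V$ of $W_D$,
\begin{equation}\label{eq:rank}
 r(V)\geq\frac{\sqrt D}{8p}-16.
\end{equation}
The independent divisors are differences of $K$-rational cusps, so
the same bound holds for the Mordell--Weil rank of $\Jac(\Vbar)$
over $K$.
\end{theorem}

\begin{corollary}[Growth of the cuspidal rank]\label{cor:growth}
Let $V$ be a component of $W_D$.
\begin{enumerate}
\item If $D=d^2$, then $r(V)\geq d/24-16$.
\item For each $\varepsilon>0$ and all sufficiently large $D$, one
has $r(V)\geq D^{1/4-\varepsilon}$.
\item For all $D$ outside a set of density zero,
\[
 \frac{\sqrt D}{\log D}\leq r(V)\leq\sqrt D\,(\log D)^3.
\]
\item Suppose that, for some $\sigma<1$, no quadratic Dirichlet
$L$-function vanishes in $\Re s>\sigma$. Then
$r(V)\gg_\sigma\sqrt D\,(\log D)^{-2/(1-\sigma)}$ for all
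sufficiently large $D$.
\end{enumerate}
\end{corollary}

Parts (1)--(3) are unconditional. The hypothesis of part (4) has
been announced with $\sigma=7/8$ in \cite{OpenAI}; we do not use it
elsewhere.

When $D=d^2$, the curve $V$ is uniformized by a subgroup of finite
index in $\SL_2(\Z)$. By Scholl's theorem \cite{Scholl}, the
weight-two Eisenstein series attached to a cuspidal divisor of degree
zero has algebraic Fourier coefficients exactly when the divisor is
torsion. Part (1) therefore gives a lattice of Eisenstein series, of
rank at least $d/24-16$, in which every nonzero element has a
transcendental coefficient.

\subsection*{Cusps that meet modulo a prime}
Call an integer $e$ \emph{admissible} if $e\equiv D\pmod2$ and
$|e|+2<\sqrt D$, and put
\[
 \lambda_e=\frac{e+\sqrt D}{2},\qquad N_e=\frac{D-e^2}{4}.
\]
Fix a prime $p$ and an embedding $K\hookrightarrow\overline\Q_p$,
with valuation $v$ normalized by $v(p)=1$. An admissible $e$ is
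\emph{$v$-close} if
\begin{equation}\label{eq:close}
 v(\lambda_e/2)>\frac1{p-1}.
\end{equation}

\begin{theorem}[Colliding cusps and their component]\label{thm:local}
Every $v$-close $e$ determines two distinct $K$-rational cusps
$P_e,Q_e$ on one component $V$ of $W_D$. There is a normal model of
$\Vbar$ over a $p$-adic ring of integers, independent of $e$, on
which they reduce to the same smooth point. Their coordinates at
that point differ by an element of valuation $v(\lambda_e/2)$.

The component $Z_e$ of the special fibre through this point
dominates $X_0(m_e)$ modulo $p$, where $m_e$ is the prime-to-$p$
part of $N_e$. If $Z_e=Z_{e'}$, then $|e|=|e'|$.
\end{theorem}
\begin{proof}
Proposition~\ref{prop:cusps} constructs the cusps, and
Lemma~\ref{lem:disc} places them on one component.
Proposition~\ref{prop:local-ring} computes the completed local ring.
The last two assertions are Proposition~\ref{prop:component}.
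\end{proof}

The first half of this theorem puts $[P_e-Q_e]$ in a torsion-free
subgroup of the formal group of the Jacobian. The second half
supplies differentials that detect one pair at a time.

\subsection*{Relation to theta derivatives and bad reduction}
M\"oller and Zagier described $W_D$ as the zero locus of derivatives
of odd theta functions, and recovered its cusps from the leading
terms of these derivatives \cite{MZ}. We use their description, in
coordinates for which two cusps lie in one $p$-adic disc. Kumar and
Mukamel observed in their examples that the bad primes divide $2D$
or one of the integers $(D-e^2)/4$, as do the primes at which cusps
of a rational $W_D$ collide. They also pointed out the relation of
these integers to the locus of products of elliptic curves
\cite[Section~1]{KM}. Reductions of particular curves $W_D$ are
studied further in \cite{BM,Muk21}. The $p$-adic logarithm is used
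here in the standard way, as in \cite{Coleman}. The new ingredients
are the disc, the identification of its component, and the resulting
independence.

\subsection*{Organization}
Section~\ref{sec:input} records the known facts about $W_D$ and
Siegel modular forms. Section~\ref{sec:theta} constructs the cusps
over $\C$ and determines their spin component.
Section~\ref{sec:model} studies the integral model, and
Section~\ref{sec:integrals} evaluates the $p$-adic logarithms.
Section~\ref{sec:proofs} chooses $e$ and $p$ and completes the proofs.

\section{The Weierstrass curves and the modular input}\label{sec:input}

\subsection{Components and cusps}
Real multiplication by $\calO_D$ means an embedding
$\calO_D\hookrightarrow\operatorname{End}\Jac(C)$ which is
self-adjoint for the principal polarization and does not extend to a
larger order in $\calO_D\otimes\Q$. We use the following results.
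\begin{enumerate}
\item[(W1)] $W_D$ is an algebraic curve, and its map to
$\mathcal M_2$ has degree one onto its image
\cite{Calta,Mc03}; see \cite[Section~1]{Muk14}.
\item[(W2)] $W_D$ has two components if $D>9$ and $D\equiv1\pmod8$,
and is irreducible otherwise \cite{Mc05}.
\item[(W3)] Every component with $D\leq41$ or $D=49$ has genus zero
\cite[Corollary~1.4]{Muk14}.
\item[(W4)] If $D$ is not a square, the cusps of $W_D$ are indexed
by a subset of the integer quadruples $(a,b,c,e)$ with $D=e^2+4bc$,
$b,c>0$ and $0\leq a<\gcd(b,c)$ \cite[Sections~3--4]{Mc05}.
\end{enumerate}

\subsection{Igusa's integral forms}
Let $R$ be the graded ring of Siegel modular forms of degree two,
level one and even weight with integral Fourier coefficients. Write
\[
 f\begin{pmatrix}\tau&z\\z&\tau'\end{pmatrix}
 =\sum_{\substack{a,c\geq0\\b^2\leq4ac}}
   c_f(a,b,c)\exp\bigl(2\pi i(a\tau+bz+c\tau')\bigr).
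\]
The coefficient depends only on the $\mathrm{GL}_2(\Z)$-class of the
binary form $(a,b,c)$. The following facts are due to Igusa
\cite{Ig62,Ig79}.

The ring $R\otimes\C$ consists of all forms of even weight, and its
Proj is the Satake compactification of $\mathcal A_2$. The ring $R$
contains the Eisenstein series $X_4,X_6$ with constant term one. It
contains cusp forms $X_{10},X_{12}$ whose coefficients at $(1,b,1)$,
for $b=-1,0,1$, are respectively $1,-2,1$ and $1,10,1$. It also
contains
\[
 G=\frac{X_4^3-X_6^2}{1728},\qquad
 X_{16}=\frac{X_4X_{12}-X_6X_{10}}{12}.
\]
Igusa's generator $Y_{12}$ is $G+144X_{12}$. The corresponding three
coefficients of $X_{16}$ are $0,1,0$. The form $X_{10}$ is nonzero
exactly at the period matrices of Jacobians of smooth curves.

On $z=0$, the forms $X_4,X_6,X_{16}$ restrict to $g(\tau)g(\tau')$
with $g=E_4,E_6,E_4\Delta$, respectively. Put
\[
 t=G/X_4^3,\qquad s=X_{16}/X_4^4,\qquad h=1/j,
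\]
where $j$ is the elliptic modular invariant. Since
$E_6^2/E_4^3=1-1728h$, we obtain
\begin{equation}\label{eq:diagonal}
 t|_{z=0}=h(\tau)+h(\tau')-1728\,h(\tau)h(\tau'),\qquad
 s|_{z=0}=h(\tau)h(\tau').
\end{equation}

By (W1) and the Torelli theorem, distinct components of $W_D$ have
distinct images in $\mathcal A_2$. The function field of each
component consists of the restrictions of ratios of modular forms of
equal weight.

\section{A theta derivative and its two cusps}\label{sec:theta}

Fix an admissible $e$, and abbreviate $\lambda=\lambda_e$ and $N=N_e$.
Admissibility gives
\begin{equation}\label{eq:Npm}
 \lambda>1,\qquad \lambda(\lambda-e)=N,\qquad
 N_\pm:=N\pm e-1=\frac{D-(e\mp2)^2}{4}\geq1.
\end{equation}

\subsection{Period matrices with real multiplication}
Consider the matrices
\[
 \Omega=\begin{pmatrix}\tau&z\\z&\tau'\end{pmatrix},\quad
 \tau'=N\tau+ez,\quad \operatorname{Im}\Omega>0,
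 \qquad T=\begin{pmatrix}0&1\\N&e\end{pmatrix}.
\]
Then $T\Omega=\Omega T^t$. Hence $T$ is an endomorphism of the
principally polarized surface $A_\Omega=\C^2/(\Z^2+\Omega\Z^2)$.
On a period $\mathbf a+\Omega\mathbf b$ it acts by
\begin{equation}\label{eq:T-action}
 (\mathbf a,\mathbf b)\longmapsto(T\mathbf a,T^t\mathbf b).
\end{equation}
This action is self-adjoint for the standard symplectic form.
Since $T^2=eT+N$, it defines an embedding of $\calO_D=\Z[T]$.
A matrix $a+bT$ with $a,b\in\Q$ is integral only if $a,b\in\Z$, so
this is real multiplication by $\calO_D$. The tangent vector
$(1,\lambda)^t$ is an eigenvector of $T$ with eigenvalue $\lambda$.

Let $\epsilon=(0,\tfrac12)^t$, and consider the odd theta function
\[
 \theta(u)=\sum_{\mathbf n\in\Z^2+\epsilon}
 \exp\bigl(\pi i\,\mathbf n^t\Omega\mathbf n
            +2\pi i\,\mathbf n^t(u+\epsilon)\bigr),\qquad u\in\C^2.
\]
The next lemma is the part of the M\"oller--Zagier description
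\cite{MZ} that we need. Its proof applies to every $D$.

\begin{lemma}[The eigenform condition]\label{lem:eigenform}
Suppose $X_{10}(\Omega)\ne0$ and
$(\partial_{u_1}+\lambda\partial_{u_2})\theta(0)=0$. Then
$A_\Omega=\Jac(C)$ for a smooth curve $C$, and the one-form $\omega$
corresponding to $d\theta(0)$ satisfies $(C,[\omega])\in W_D$.
\end{lemma}
\begin{proof}
The first hypothesis gives the curve $C$. The divisor of $\theta$ is
a symmetric theta divisor through the origin. It is therefore the
Abel--Jacobi image of $C$ based at a Weierstrass point $w$. This
image is smooth, so $d\theta(0)\ne0$, and its tangent line at the
origin is $\ker d\theta(0)$. Thus $\omega$ vanishes at $w$, and has
divisor $2w$. By the second hypothesis its kernel is the eigenline
spanned by $(1,\lambda)^t$. Hence $\omega$ is an eigenform.
\end{proof}

\subsection{Expansions in two integral parameters}
Put
\[
 x=\exp\bigl(\pi i(\tau+z)\bigr),\qquad
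 y=\exp\bigl(\pi i(\tau-z)\bigr).
\]
For $k\in\Z$ and $l\geq0$ define the nonnegative integers
\[
 \alpha_\pm(k,l)=\frac{(l\pm k)(l\pm k+1)}2+\frac{l(l+1)}2N_\pm.
\]

\begin{lemma}[The theta derivative]\label{lem:F}
One has
$(\partial_{u_1}+\lambda\partial_{u_2})\theta(0)
=-2\pi\exp(\pi i\tau'/4)F(x,y)$, where
\begin{equation}\label{eq:F}
 F(x,y)=\sum_{l\geq0}\sum_{k\in\Z}(-1)^l
    \bigl(2k+(2l+1)\lambda\bigr)x^{\alpha_+(k,l)}y^{\alpha_-(k,l)}.
\end{equation}
This series belongs to both $\Z[\lambda][x][[y]]$ and
$\Z[\lambda][y][[x]]$, and
\begin{align}
 F(x,y)&\equiv\lambda+(\lambda+2)x+(\lambda-2)y\pmod{xy},
                                        \label{eq:F-linear}\\
 F(x,x)&\in\lambda\,\Z[[x]].            \label{eq:F-diagonal}
\end{align}
\end{lemma}
\begin{proof}
The terms $\mathbf n$ and $-\mathbf n$ contribute equally to the
derivative. For $\mathbf n=(k,l+\frac12)^t$ with $l\geq0$, their sum is
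\[
 -2\pi(-1)^l\bigl(2k+(2l+1)\lambda\bigr)
 \exp\Bigl(\pi i\bigl(k^2\tau+k(2l+1)z+l(l+1)\tau'+\tau'/4\bigr)\Bigr).
\]
Substitute $\tau'=N\tau+ez$ in the term $l(l+1)\tau'$. The resulting
exponents of $x$ and $y$ are
\[
 \tfrac12\bigl(k^2\pm k(2l+1)+l(l+1)(N\pm e)\bigr)=\alpha_\pm(k,l).
\]
This proves \eqref{eq:F}. Since $N_\pm\geq1$, each value of
$\alpha_+$ or $\alpha_-$ occurs only finitely often. Moreover
$\alpha_-=0$ exactly when $l=0$ and $k\in\{0,1\}$, and $\alpha_+=0$
exactly when $l=0$ and $k\in\{0,-1\}$. This gives
\eqref{eq:F-linear}. Finally $\alpha_++\alpha_-=k^2+l(l+1)N$ is even
in $k$, so the contributions of $2k$ cancel when $y=x$.
\end{proof}

\begin{lemma}[Restrictions of modular forms]\label{lem:forms}
For $f\in R$, the function $f(\Omega)$ is given by a series
$f^\flat(x,y)$ in both $\Z[x][[y]]$ and $\Z[y][[x]]$.
One has $X_4^\flat\equiv1\pmod{xy}$ and
\begin{equation}\label{eq:t}
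 s^\flat\in\Z[[x,y]],\qquad t^\flat\in xy\,\Z[[x,y]]^\times.
\end{equation}
Modulo $y^{N-e+1}$,
\begin{equation}\label{eq:leading}
 X_{10}^\flat\equiv(x-x^{-1})^2x^{N+e+4}y^{N-e},\qquad
 X_{16}^\flat\equiv x^{N+e+4}y^{N-e}.
\end{equation}
The same congruences hold after interchanging $x,y$ and replacing
$e$ by $-e$.
\end{lemma}
\begin{proof}
The Fourier index $(a,b,c)$ contributes the monomial
\[
 x^{(a+b+c)+cN_+}\,y^{(a-b+c)+cN_-}.
\]
The numbers $a\pm b+c$ are values of a positive semidefinite form,
so they are nonnegative. The form $(a,b,c)$ is equivalent to
$(a\pm b+c,\,b\pm2c,\,c)$. Bounding either exponent therefore bounds
all three coefficients of an equivalent form, and hence bounds
$a,b,c$. This proves the first assertion.

If $c=0$, the monomial is $(xy)^a$. If $c\geq1$, it is divisible by
$xy$ and has total degree $2a+2cN\geq4$. The terms of $X_4$ and $G$
with $c=0$ are the expansions of $E_4$ and $\Delta$. Thus
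$X_4^\flat\equiv1\pmod{xy}$, and $G^\flat$ is $xy$ times a series
with constant term one. This proves \eqref{eq:t}.

For a cusp form both $c$ and $a-b+c$ are positive. The least
exponent of $y$ is $1+N_-=N-e$, attained for $c=1$ and
$a=b\in\{1,2,3\}$. These indices are equivalent to $(1,a-2,1)$, and
their exponents of $x$ are $2a+N+e$. The coefficients listed in
Section~\ref{sec:input} give \eqref{eq:leading}. Replacing $b$ by
$-b$ gives the symmetric assertion.
\end{proof}

\subsection{The two branches}
By \eqref{eq:F-linear}, the equations $F(x,0)=0$ and $F(0,y)=0$ have
the simple roots
\[
 x_0=-\frac{\lambda}{\lambda+2},\qquad
 y_0=-\frac{\lambda}{\lambda-2}.
\]
All assertions about the second root assume $\lambda\ne2$. The formal
implicit function theorem gives unique series $\xi\in K[[y]]$ and
$\eta\in K[[x]]$ with
\[
 F(\xi(y),y)=0,\quad \xi(0)=x_0,\qquad
 F(x,\eta(x))=0,\quad \eta(0)=y_0.
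\]
They remain the unique solutions over every extension of $K$.

\begin{proposition}[The cusps attached to $e$]\label{prop:cusps}
There is a component $V$ of $W_D$ such that a modular form $f$
vanishes on $V$ if and only if $f^\flat(\xi(y),y)=0$. The image of
$V$ in $\mathcal A_2$ is defined over $K$, and so determines a model
of $\Vbar$ over $K$. For every extension $K'/K$, substitution gives
an embedding $K'(V)\hookrightarrow K'((y))$, whose place is a
$K$-rational cusp $P_e$.

The series $\eta$ defines a $K$-rational cusp $Q_e$ of a component of
$W_D$ in the same way. If $\lambda^2\notin\{2,4\}$, then $P_e\ne Q_e$.
\end{proposition}
\begin{proof}
We have
\[
 2\pi\operatorname{Im}\Omega
 =-\log|x|\begin{pmatrix}1&1\\1&N+e\end{pmatrix}
  -\log|y|\begin{pmatrix}1&-1\\-1&N-e\end{pmatrix}.
\]
Both matrices on the right are positive definite by \eqref{eq:Npm}.
Hence $\operatorname{Im}\Omega>0$ for $x$ near $x_0$ and small
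nonzero $y$. The series $F$ and $f^\flat$ converge absolutely there,
and therefore near $(x_0,0)$. In particular $\xi$ converges.

Since $\lambda>1$, we have $x_0\ne0,\pm1$. By \eqref{eq:leading},
$X_{10}$ is nonzero at $(\xi(y),y)$ for small $y\ne0$.
Lemmas~\ref{lem:eigenform} and~\ref{lem:F} show that this punctured
disc maps into the image of $W_D$. The function $X_{10}^2/X_4^5$ is
nonzero on it and tends to zero with $y$, so the map is nonconstant.
Its Zariski closure is thus the closure of the image of one
component $V$. This proves the first assertion.

In each weight, the condition $f^\flat(\xi(y),y)=0$ is a system of
linear equations over $K$. Its solution space commutes with field
extension. This gives the model and the embeddings. The associated
place has residue field $K$. It is a zero of $X_{10}^2/X_4^5$, which
has no zero on $V$, so it is a cusp. The argument for $\eta$ is the
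same, since $y_0\ne0,\pm1$.

By \eqref{eq:leading}, the values of $X_{10}/X_{16}$ at $P_e$ and
$Q_e$ are
\[
 (x_0-x_0^{-1})^2=\frac{16(\lambda+1)^2}{\lambda^2(\lambda+2)^2},
 \qquad
 (y_0-y_0^{-1})^2=\frac{16(\lambda-1)^2}{\lambda^2(\lambda-2)^2}.
\]
Equality requires
$(\lambda+1)(\lambda-2)=\pm(\lambda-1)(\lambda+2)$, that is,
$\lambda=0$ or $\lambda^2=2$.
\end{proof}

\subsection{The spin component}
The invariant in the following proof is a version of McMullen's spin
invariant \cite{Mc05}. We need only that it is locally constant.

\begin{lemma}[Dependence on $e$ modulo four]\label{lem:spin}
Suppose $D>9$ and $D\equiv1\pmod8$. One component of $W_D$ contains
the cusps $P_e$ with $e\equiv1\pmod4$, and the other contains those
with $e\equiv3\pmod4$.
\end{lemma}
\begin{proof}
Let $(C,[\omega])\in W_D$. There are two elements $S\in\calO_D$ of
trace zero with $S^2=D$. Choose the one acting by $+\sqrt D$ on the
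tangent line $\ker\omega$. Its eigenspaces on $H_1(C,\R)$ are
$\ker\omega$ and the symplectic complement. Hence $S$ varies
continuously with $(C,[\omega])$, and it is locally constant because
it is integral. The element $U=(1+S)/2\in\calO_D$ satisfies
$U^2-U=(D-1)/4$. It is therefore a self-adjoint idempotent on
$H_1(C,\mathbb F_2)=\Jac(C)[2]$, and its image is nondegenerate.

If $w$ is the zero of $\omega$, the theta characteristic
$\mathcal L=\calO_C(w)$ defines the quadratic form
\[
 \varphi(\gamma)=h^0(\mathcal L\otimes\gamma)+h^0(\mathcal L)\bmod2
 \qquad(\gamma\in\Jac(C)[2]).
\]
This form is locally constant in families \cite{Mumford}. The Arf
invariant of $\varphi$ on the image of $U$ is consequently constant
on each component of $W_D$.

We compute it on the branch through $P_e$. By Riemann's singularity
theorem, $\varphi(\gamma)$ is the sum of the multiplicities of
$\theta$ at $0$ and $\gamma$, modulo two. The parity formula for
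theta characteristics gives
\[
 \varphi(\mathbf a,\mathbf b)=a_1b_1+a_2b_2+a_2+b_2
 \qquad\text{at }\gamma=(\mathbf a+\Omega\mathbf b)/2.
\]
Here $e$ is odd and $N$ is even. By \eqref{eq:T-action}, symplectic
bases for the eigenspaces of $T$ modulo two are
\[
 \begin{array}{c|cc|c}
 \text{eigenvalue}&\multicolumn{2}{c|}{\text{basis }(\mathbf a;\mathbf b)}
                  &\text{values of }\varphi\\\hline
 0&(1,0;0,0)&(0,0;1,1)&0,\ 1\\
 1&(1,1;0,0)&(0,0;0,1)&1,\ 1
 \end{array}
\]
Their Arf invariants are $0$ and $1$, respectively. Since
$\ker\omega$ is spanned by $(1,\lambda)^t$, we have $S=2T-e$ and
$U=T+(1-e)/2$. The invariant is thus $1$ for $e\equiv1\pmod4$ and
$0$ for $e\equiv3\pmod4$. Both values occur, since $e=\pm1$ are
admissible. The assertion follows from (W2).
\end{proof}

\section{The integral model at a pair of colliding cusps}\label{sec:model}

Fix $p$ and the embedding $K\hookrightarrow\overline\Q_p$. Let $L$
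be a finite extension of $\Q_p$ containing $K$, with ring of integers
$O$, uniformizer $\varpi$ and residue field $\kappa$. In this section
$e$ is $v$-close, and $\mu=\lambda/2\in\varpi O$. In particular
$\lambda^2\notin\{2,4\}$, and $p$ divides $N=\lambda(\lambda-e)$.
The prime $p=2$ is allowed.

\subsection{The formal disc}
By \eqref{eq:F}, the series $F/2$ has coefficients in $O$. Put
\[
 A=O[[x,y]]/(F/2).
\]

\begin{lemma}[One disc contains both branches]\label{lem:disc}
The natural maps $O[[x]]\to A$ and $O[[y]]\to A$ are isomorphisms,
and $y=x$ in $A/\varpi A$. The cusps $P_e,Q_e$ lie on the same
component $V$. The map $f\mapsto f^\flat$ induces an embedding
$L(V)\hookrightarrow\Frac A$, under which the primes $(y)$ and $(x)$
of $A$ induce the places $P_e$ and $Q_e$.
\end{lemma}
\begin{proof}
Equation \eqref{eq:F-linear} reads
\[
 F/2\equiv\mu+(1+\mu)x-(1-\mu)y\pmod{xy}.
\]
Both linear coefficients are units, so Weierstrass preparation gives
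the two isomorphisms. By \eqref{eq:F-diagonal}, the reduction of
$F/2$ is divisible by $x-y$. Its linear term is $x-y$, so the quotient
is a unit. Hence $y=x$ in $A/\varpi A$.

The image of $x$ in $A=O[[y]]$ solves $F(\,\cdot\,,y)=0$ and has
constant term $x_0$. By uniqueness it is $\xi(y)$. Thus the image of
$f^\flat$ is $f^\flat(\xi(y),y)$. Likewise, its image in $A=O[[x]]$
is $f^\flat(x,\eta(x))$. It follows that the same forms in
$R\otimes K$ vanish on the two branches. Proposition~\ref{prop:cusps}
now shows that the components agree, and gives the embedding and the
two places.
\end{proof}

\subsection{The completed local ring}
By \eqref{eq:t}, the function $t$ is nonzero on $V$ and vanishes at
$P_e$ and $Q_e$. Let $\calV$ be the normalization in $L(V)$ of the
projective $t$-line over $O$. It is a normal, flat, projective model
of $\Vbar_L$, and its definition does not involve $e$.

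By the reduced fibre theorem \cite{BLR}, the normalized base change
of such a model has geometrically reduced special fibre after a
finite extension of the ground field. We enlarge $L$ once so that
$\calV_\kappa$ is geometrically reduced.

\begin{proposition}[The common reduction is a smooth point]
\label{prop:local-ring}
The cusps $P_e,Q_e$ reduce to the same point
$\mathfrak z_e\in\calV(\kappa)$, and the embedding of
Lemma~\ref{lem:disc} induces an isomorphism
\[
 \widehat\calO_{\calV,\mathfrak z_e}\simeq A=O[[x]].
\]
Thus $\calV$ is smooth over $O$ at $\mathfrak z_e$. In this coordinate,
\begin{equation}\label{eq:coordinates}
 x(Q_e)=0,\qquad x(P_e)=x_0=-\frac{\mu}{1+\mu}.
\end{equation}
\end{proposition}
\begin{proof}
Let $B$ be the integral closure of $O[t]$ in $L(V)$. Since $t\in A$
and $A$ is normal, $B\subset A$. The maximal ideal of $A$ contracts
to a $\kappa$-rational point $\mathfrak z_e$ of
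$\operatorname{Spec}B$ above $(\varpi,t)$. The two maps
\begin{equation}\label{eq:sections}
 B\longrightarrow A/(y)=O,\qquad B\longrightarrow A/(x)=O
\end{equation}
are the sections $P_e,Q_e$. Both pass through $\mathfrak z_e$, and
both send $t$ to zero.

Let $\widehat B$ be the completed local ring at $\mathfrak z_e$. By
excellence it is a normal domain of dimension two, finite over
$O[[t]]$. Lemma~\ref{lem:disc} and \eqref{eq:t} give
\[
 A/(\varpi,t)=\kappa[[x]]/(x^2).
\]
Hence $A$ is generated by two elements as an $O[[t]]$-module. The
map $\widehat B\to A$ is finite, and it is injective because both
rings are domains of dimension two. We obtain finite extensions
\[
 O[[t]]\subset\widehat B\subset A
\]
of normal domains, of total degree at most two.

If the first extension had degree one, then $\widehat B=O[[t]]$, and
the two maps in \eqref{eq:sections} would agree. This contradicts
$P_e\ne Q_e$. Hence the second extension has degree one, and
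$\widehat B=A$ by normality. Setting $x=0$ or $y=0$ in $A$ gives
\eqref{eq:coordinates}.
\end{proof}

\subsection{The component through the common reduction}
Let $Z_e$ be the unique irreducible component of $\calV_\kappa$
through $\mathfrak z_e$, and let $\widetilde Z_e$ be its
normalization. This is a smooth projective curve with a rational
point, so it is geometrically connected. Write $N=p^nm$ with
$p\nmid m$ and $n\geq1$.

\begin{proposition}[The modular quotient of $Z_e$]\label{prop:component}
There is a nonconstant map $\widetilde Z_e\to X_0(m)_\kappa$. In
particular, the genus of $\widetilde Z_e$ is at least that of
$X_0(m)$. If $e'$ is also $v$-close, $P_{e'}\in\Vbar$ and
$Z_{e'}=Z_e$, then $|e'|=|e|$.
\end{proposition}
\begin{proof}
The functions $s,t$ lie in
$A\cap L(V)=\calO_{\calV,\mathfrak z_e}$, and so restrict to elements
of $\kappa(Z_e)\subset\kappa((x))$. Their expansions are obtained by
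setting $y=x$. This is the substitution $z=0$, $\tau'=N\tau$.
Put $q=x^2$, and regard $j$ and $h$ as series in $q$. With
$h_1=h(q)$ and $h_2=h(q^N)$, equation \eqref{eq:diagonal} gives
\begin{equation}\label{eq:reduced-st}
 t=h_1+h_2-1728h_1h_2,\qquad s=h_1h_2\qquad\text{in }\kappa((q)).
\end{equation}

By Igusa's theorem \cite{Ig59}, $X_0(m)$ has good reduction at $p$,
and its function field over $\kappa$ is $E=\kappa(j(q),j(q^m))$,
which is separable over $\kappa(j(q))$. In characteristic $p$ we have
$j(q^N)=j(q^m)^{p^n}$. Separability therefore gives
$E=\kappa(h_1,h_2)$.

The degree of $E$ over $\kappa(s,t)=\kappa(h_1+h_2,h_1h_2)$ is at
most two. If it were two, an automorphism of $E$ would interchange
the distinct elements $h_1,h_2$. But $h_2$ is a $p$th power in $E$,
whereas $h_1=q+\cdots$ is not. Hence
$E=\kappa(s,t)\subset\kappa(Z_e)$. This gives the map and the genus
inequality.

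For the last assertion, let $\Phi_N$ be the classical modular
polynomial. It is symmetric, so the equation
$\Phi_N(1/h_1,1/h_2)=0$ becomes a polynomial relation between $s$
and $t$ after clearing denominators. This relation holds on $Z_e$.
If $Z_{e'}=Z_e$, we may expand it at $\mathfrak z_{e'}$. With
$N'=N_{e'}$, equation \eqref{eq:reduced-st} for $e'$ gives
\[
 \Phi_N\bigl(j(q),j(q^{N'})\bigr)=0\qquad\text{in }\kappa((q)).
\]
The polynomial $\Phi_N(j(q),\,\cdot\,)$ splits over
$\Z[\zeta_N]((q^{1/N}))$, with roots $j(\zeta q^{a/d})$, where
$ad=N$ and $\zeta^d=1$. Reduce this factorization modulo a prime
above $p$. Every root has a pole of order $a/d\leq N$ in $q$, so
$N'\leq N$. By symmetry $N'=N$, and thus $|e'|=|e|$.
\end{proof}

\section{Logarithms of the cuspidal divisors}\label{sec:integrals}

Retain the model $\calV$, and assume that $\Vbar$ has genus $g\geq1$.
Put $J=\Jac(\Vbar_L)$. For each $v$-close $e$ with $P_e\in\Vbar$, put
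\[
 \delta_e=[P_e-Q_e]\in J(L),\qquad
 x_e=-\frac{\lambda_e}{\lambda_e+2}.
\]
Then $v(x_e)>1/(p-1)$ by \eqref{eq:close} and \eqref{eq:coordinates}.
A regular differential $\beta$ on $\Vbar_L$ is a linear form on the
Lie algebra of $J$. Composing it with the $p$-adic logarithm gives a
homomorphism $I_\beta\colon J(L)\to L$.

\subsection{A single pair of cusps}

\begin{lemma}[The leading term of the logarithm]\label{lem:log}
The class $\delta_e$ has infinite order. If a regular differential
$\beta$ has the expansion $\sum_{n\geq0}a_nx^n\,dx$ at
$\mathfrak z_e$, with all $a_n\in O$, then
\begin{equation}\label{eq:log}
 I_\beta(\delta_e)/x_e\equiv a_0\pmod\varpi.
\end{equation}
\end{lemma}
\begin{proof}
The Abel--Jacobi map based at $Q_e$ extends to a map from the smooth
locus of $\calV$ to the N\'eron model of $J$. It sends the section
$Q_e$ to the identity. By Proposition~\ref{prop:local-ring}, its
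completion at $\mathfrak z_e$ is given, in parameters
$w=(w_1,\ldots,w_g)$ of the formal group, by series
$w_i(x)\in xO[[x]]$. Thus $\delta_e$ is the point $w(x_e)$ of the
formal group. It is nonzero because $P_e\ne Q_e$ and $g\geq1$. Put
\[
 \rho=\min_i v\bigl(w_i(x_e)\bigr),\qquad \frac1{p-1}<\rho<\infty.
\]

Write the formal logarithm as $w+\sum_{n\geq2}\ell_n(w)$, with
$\ell_n$ homogeneous of degree $n$. Its partial derivatives are the
coefficients of the invariant differentials, and so are integral.
Euler's identity shows that $n\ell_n$ has integral coefficients.
Since $v(n)\leq(n-1)/(p-1)$, the coordinates of $\ell_n(w(x_e))$ have
valuation at least $n\rho-v(n)>\rho$. The logarithm of $\delta_e$ is
therefore nonzero, and $\delta_e$ has infinite order.

Applying $\beta$ to the logarithm of $w(x)$ gives the formal primitive
of $\beta$ that vanishes at $x=0$. Consequently
\[
 I_\beta(\delta_e)=\sum_{n\geq0}\frac{a_n}{n+1}x_e^{n+1}.
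\]
For $n\geq1$ we have $nv(x_e)>v(n+1)$, which proves \eqref{eq:log}.
\end{proof}

\subsection{Pairs on distinct components}

\begin{proposition}[Independence]\label{prop:independence}
Let $\Sigma$ be a set of nonnegative $v$-close integers such that,
for every $e\in\Sigma$, the cusp $P_e$ lies on $\Vbar$ and
$X_0(m_e)$ has positive genus. Then the classes $\delta_e$,
$e\in\Sigma$, are linearly independent over $\Z$.
\end{proposition}
\begin{proof}
The normal surface $\calV$ is Cohen--Macaulay. Its relative dualizing
sheaf $\omega_{\calV/O}$ is therefore flat over $O$ and commutes with
base change. Its module of sections is free of rank $g$, and the
reduction of this module injects into
$H^0(\calV_\kappa,\omega_{\calV_\kappa})$. The special fibre is
geometrically reduced and geometrically connected, of arithmetic
genus $g$. By duality the last space has dimension $g$. Hence
\begin{equation}\label{eq:lifting}
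 H^0(\calV,\omega_{\calV/O})\longrightarrow
 H^0(\calV_\kappa,\omega_{\calV_\kappa})
\end{equation}
is surjective.

By Proposition~\ref{prop:component}, the components $Z_e$,
$e\in\Sigma$, are distinct, and each $\widetilde Z_e$ has positive
genus. Its canonical system has no base point. Choose a regular
differential on $\widetilde Z_e$ which is nonzero at $\mathfrak z_e$.
The trace map for the finite morphism
$\widetilde Z_e\to\calV_\kappa$ sends it to a section of
$\omega_{\calV_\kappa}$. On the smooth locus of $\calV_\kappa$, this
section is the chosen differential on $Z_e$ and is zero on all other
components. Lift it by \eqref{eq:lifting} to a section $\beta_e$.

The expansion of $\beta_e$ at every $\mathfrak z_{e'}$ has integral
coefficients. Its constant term is a unit for $e'=e$, and is
divisible by $\varpi$ for $e'\ne e$. By \eqref{eq:log}, the matrix
\[
 \bigl(I_{\beta_e}(\delta_{e'})/x_{e'}\bigr)_{e,e'\in\Sigma}
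\]
has entries in $O$ and reduces to an invertible diagonal matrix. Thus
$(I_{\beta_e}(\delta_{e'}))$ is nonsingular. Applying the
homomorphisms $I_{\beta_e}$ to an integral relation among the
$\delta_{e'}$ shows that all its coefficients vanish.
\end{proof}

\section{The classification and the rank estimates}\label{sec:proofs}

\subsection{A divisor of infinite order on every component of positive genus}
\label{subsec:classification}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
In genus zero the Jacobian is trivial. Suppose $\Vbar$ has positive
genus. By (W3), $D\geq44$ and $D\ne49$. By Lemma~\ref{lem:log}, it
suffices to find an admissible $e$ with $P_e\in\Vbar$ which is
$v$-close for some prime and some embedding.

If $D$ is not a square, the embedding can be chosen to send
$\lambda_e$ to either root of $X^2-eX-N_e$. When $p\mid N_e$ and
$p\nmid e$, one of these roots has valuation $v_p(N_e)$.

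\emph{Odd nonsquare discriminants.}
Both $e=1$ and $e=-1$ are admissible. By (W2) and
Lemma~\ref{lem:spin}, one of them satisfies $P_e\in\Vbar$. Here
$N_e=(D-1)/4\geq11$. If $N_e$ has an odd prime factor $p$, we can
arrange $v(\lambda_e/2)\geq1>1/(p-1)$. Otherwise $16\mid N_e$, and at
$p=2$ we can arrange $v(\lambda_e/2)\geq3>1$.

\emph{Even nonsquare discriminants.}
The curve $W_D$ is irreducible, and $e=2$ is admissible, with
$N_e=D/4-1\geq10$. An odd prime factor of $N_e$ is treated as before.
Otherwise $16\mid N_e$. Then $\lambda_e/2$ is a root of
$X^2-X-N_e/4$, and at $p=2$ we can arrange $v(\lambda_e/2)\geq2>1$.

\emph{Square discriminants.}
Write $D=d^2$ with $d\geq8$. The integers $e=6-d$ and $e=12-d$ are
admissible, with $\lambda_e=3$ and $\lambda_e=6$. Both are $v$-close
for $p=3$. They differ by $2$ modulo $4$, so (W2) and
Lemma~\ref{lem:spin} show that one of them satisfies $P_e\in\Vbar$.
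\end{proof}

\paragraph{The first example.}
For $D=44$ the proof selects $e=2$, $\lambda_e=1+\sqrt{11}$ and
$N_e=10$. Take $p=5$, with $\sqrt{11}\equiv-1\pmod5$. The two cusps
have $5$-adic distance $1/5$, and their difference has infinite
order. This is consistent with $\mathcal C(W_{44})\simeq\Z^2$
\cite[Theorem~1.8]{KM}.

\subsection{Counting pairs at one prime}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We may assume $\sqrt D>128p$. Choose an embedding
$K\hookrightarrow\Q_p$. By (W2) and Lemma~\ref{lem:spin}, there is a
class $e_0$ modulo $4$, with $e_0\equiv D\pmod2$, such that
$P_e\in\Vbar$ for every admissible $e\equiv e_0\pmod4$. Consider the
integers satisfying
\[
 0\leq e\leq\tfrac12\sqrt D,\qquad e\equiv e_0\pmod4,\qquad
 e\equiv-\sqrt D\pmod{p\Z_p}.
\]
There are at least $\sqrt D/(8p)-1$ of them. Each is admissible, and
is $v$-close because $v(\lambda_e/2)\geq1$.

The corresponding integers $N_e$ are distinct and lie in
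$[3D/16,D/4]$. The ratio of any two is less than $p$, so their
prime-to-$p$ parts $m_e$ are distinct. The curve $X_0(m)$ has genus
zero for exactly fifteen values of $m$, namely $1,\ldots,10$, $12$,
$13$, $16$, $18$ and $25$. Removing them leaves a set $\Sigma$ with
at least $\sqrt D/(8p)-16$ elements. The curve $\Vbar$ has positive
genus by \cite[Corollary~1.4]{Muk14}. Now
Proposition~\ref{prop:independence} proves \eqref{eq:rank}. The cusps
used are $K$-rational by Proposition~\ref{prop:cusps}.
\end{proof}

\subsection{Growth with the discriminant}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
For a square $D$, take $p=3$ in Theorem~\ref{thm:rank}. This proves
(1), and also (2) and (4) for squares. Assume from now on that $D$ is
not a square. Let $p(D)$ be the least odd prime with
$\bigl(\frac Dp\bigr)=1$. Theorem~\ref{thm:rank} applies to $p(D)$.

Pollack proves that, for all $M$ large in terms of $\varepsilon$,
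every quadratic character modulo $M$ takes the value $1$ at no fewer
than $\log M$ primes up to $M^{1/4+\varepsilon}$
\cite[Theorem~1.3]{Pollack}. Applied to the Kronecker symbol modulo
$D$, this gives $p(D)\leq D^{1/4+\varepsilon/2}$ for large $D$.
Part (2) follows.

For each odd prime $p$, the condition $\bigl(\frac Dp\bigr)=1$ holds
for a proportion $(p-1)/(2p)\geq1/3$ of the discriminants. Finitely
many such conditions are independent. Hence $p(D)\leq\frac19\log D$
outside a set of density zero, which gives the lower bound in (3).
If $c(D)$ is the number of cusps of $W_D$, then (W4) gives
\[
 \sum_{\substack{D\leq M\\D\ \mathrm{nonsquare}}}c(D)
 \ll\sqrt M\sum_{bc\leq M}\gcd(b,c)
 \ll\sqrt M\sum_{n\leq\sqrt M}n\,\frac{M\log M}{n^2}
 \ll M^{3/2}(\log M)^2.
\]
Thus only $O(M/\log M)$ of these discriminants in $[M/2,M]$ have
$c(D)>\sqrt D(\log D)^3$. Since $r(V)\leq c(D)$, this proves the
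upper bound in (3).

For (4), let $\chi$ be the primitive quadratic character of $K$, and
put $\sigma'=(1+\sigma)/2$. On $\Re s=\sigma'$ the hypothesis gives
the standard estimate $(L'/L)(s,\chi)\ll_\sigma\log(D(|s|+2))$.
Mellin inversion and the prime number theorem yield
\[
 \sum_{n\leq M}(1+\chi(n))\Lambda(n)\Bigl(1-\frac nM\Bigr)
 =\Bigl(\frac12+o(1)\Bigr)M+O_\sigma\bigl(M^{\sigma'}\log D\bigr),
\]
where the $o(1)$ is independent of $D$. If $M<p(D)$, only higher
prime powers and primes dividing $2D$ contribute to the left side.
It is then $O(\sqrt M+\log D)$. Hence
$p(D)\ll_\sigma(\log D)^{2/(1-\sigma)}$, and (4) follows from
Theorem~\ref{thm:rank}.
\end{proof}

\paragraph{Scope of the results.}
Theorems~\ref{thm:classification} and~\ref{thm:rank} hold for all
discriminants and all components, and their divisors are explicit.
The threshold in Corollary~\ref{cor:growth}(2) is ineffective,
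because Pollack's theorem uses Siegel's bound. Part (3) determines
the exponent of the rank for almost all $D$; we do not determine the
rank exactly. The argument does not treat the imprimitive
Teichm\"uller curves generated by forms with two simple zeros, or
Teichm\"uller curves in higher genus.

\end{document}
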